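\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\D}{\Delta}
\newcommand{\G}{\Gamma}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\wid}{\operatorname{width}}
\newcommand{\class}[2]{\left\{\begin{array}{c}\hbox{#1}\\ \hbox{#2}\end{array}\right\}}

\begin{document}
\title{Dimension-Free Colorings for the $h$-vectors of\\ Cohen-Macaulay Flag Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
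\maketitle

\begin{abstract}
We prove that the $h$-vector $(1,h_1,\ldots,h_r)$ of a Cohen-Macaulay flag complex of any dimension is the $f$-vector of a simplicial complex that can be colored with $100r$ colors. This is best possible up to the constant. We also obtain a sharp bound in terms of a geometric width, which extends both Frohmader's theorem and Eckhoff's upper bound theorem for boxes, and a colored form of the Eisenbud-Green-Harris inequalities for quadratic algebras.
\end{abstract}

\section{Introduction}

Kruskal and Katona described the $f$-vectors of simplicial complexes, and Frankl, F\"uredi and Kalai \cite{FFK} described those of $q$-colorable complexes. The smaller $q$ is, the stronger their inequalities become. Frohmader \cite{Fr} proved that the $f$-vector of a $(d-1)$-dimensional flag complex satisfies them with $q=d$, as Eckhoff and Kalai had conjectured. Constantinescu and Varbaro \cite{CV} studied the corresponding problem for $h$-vectors. They were motivated by the next two statements.

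\begin{conjecture}[Kalai]\label{kalai}
Every Cohen-Macaulay flag complex has the $f$-vector of a Cohen-Macaulay balanced complex.
\end{conjecture}

\begin{conjecture}[Eisenbud, Green and Harris \cite{EGH}]\label{egh}
The $h$-vector of a quadratic Artinian algebra is the $f$-vector of a simplicial complex.
\end{conjecture}

By \cite{BFS}, the first one says that the $h$-vector of a $(d-1)$-dimensional Cohen-Macaulay flag complex is the $f$-vector of a $d$-colorable complex. Browder \cite{Br} proved this for complexes that are close to being balanced. Caviglia, Constantinescu and Varbaro \cite{CCV} showed that such an $h$-vector is always an $f$-vector, with only the trivial bound $h_1$ on the number of colors; see also the survey \cite{Zh}. Conjecture \ref{egh} was recently proved in characteristic zero in the preprint \cite{OA}.

Constantinescu and Varbaro went further and conjectured that these $h$-vectors are $f$-vectors of flag complexes \cite[Conjecture 1.5]{CV}. Say that $(1,h_1,\ldots,h_r)$, with $h_r\neq0$, has \emph{degree} $r$. Together with Frohmader's theorem, their conjecture predicts that $r$ colors suffice, however large the dimension is. They verified this for $r=2$. None of the results above bounds the number of colors in terms of $r$ when $r\geq3$. Our main result (Theorem \ref{main}) gives such a bound, of the right order of magnitude:
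\[
\class{$h$-vectors of degree $r$ of}{Cohen-Macaulay flag complexes}
\subseteq
\class{$f$-vectors of $100r$-colorable}{simplicial complexes}.
\]
At least $r$ colors are always needed. Without flagness there is no bound at all: $(1,n,\binom n2)$ is the $h$-vector of a Cohen-Macaulay balanced complex, and it needs $n$ colors.

Section 2 collects the notation and the known results that we use. In Section 3 we define the \emph{width} of a flag complex and prove the following sharp inclusion (Theorem \ref{widththm}):
\[
\class{$h$-vectors of Cohen-Macaulay}{flag complexes of width $q$}
\subseteq
\class{$f$-vectors of $q$-colorable}{simplicial complexes}.
\]
The nerve of a family of boxes in $\mathbb R^q$, or of convex subcomplexes of a $q$-dimensional CAT(0) cube complex, has width at most $q$. Moreover the width never exceeds $d$, so Conjecture \ref{kalai} is a special case.

The main theorem is proved in Section 4. It rests on an inequality for the growth of Hilbert functions in terms of induced matchings (Proposition \ref{growth}). In Section 5 we apply the same estimates to arbitrary quadrics. Combined with \cite{OA}, they strengthen Conjecture \ref{egh} in characteristic zero as follows (Theorem \ref{quadratic}):
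\[
\class{$h$-vectors of degree $r$ of}{quadratic Artinian algebras}
\subseteq
\class{$f$-vectors of $10r^4$-colorable}{simplicial complexes}.
\]

In Section 6 we extend Eckhoff's upper bound theorem for boxes \cite{Ec} to all flag complexes of a given width. We do not know whether $100r$ can be replaced by $r$ in the main theorem, and we do not decide the conjecture of \cite{CV}. For shellable complexes we prove the first of the inequalities that $r$ colors would give (Proposition \ref{turan}).

\section{Preliminaries}

We refer to \cite{St} for Stanley-Reisner rings and shellings. Extending the field $K$ affects neither Hilbert functions nor Cohen-Macaulayness, so we assume that $K$ is infinite.

A \emph{$k$-set} of a simplicial complex is a face with $k$ elements. Thus $(h_0,h_1,\ldots)$ is the $f$-vector of $\G$ if $\G$ has exactly $h_k$ $k$-sets for all $k$. A complex is \emph{$q$-colorable} if its graph is, and \emph{balanced} if it is $(\dim+1)$-colorable. Split $n$ vertices into $q$ classes whose sizes differ by at most one. The sets with at most one vertex in each class form the \emph{Tur\'an complex} $T(n,q)$. Its number of $k$-sets, $t_k(n,q)$, is the maximum among $q$-colorable complexes on $n$ vertices.

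Let $C_q$ be the complex of all sets of positive integers with distinct residues modulo $q$, and let $C_0=\{\emptyset\}$. A subcomplex of $C_q$ is \emph{compressed} if, for each $k$, its $k$-sets are the first ones of $C_q$ in the rev-lex order. For a fixed $k\geq1$, we call a pair $(a,b)$ \emph{$q$-admissible} if some $q$-colorable complex has at most $a$ $k$-sets and at least $b$ $(k+1)$-sets.

\begin{thm}[Frankl, F\"uredi and Kalai \cite{FFK}]\label{ffk}
Every $q$-colorable complex has the $f$-vector of a compressed subcomplex of $C_q$. For $q\geq1$, a finite sequence $(1,h_1,h_2,\ldots)$ of nonnegative integers is the $f$-vector of a $q$-colorable complex if and only if $(h_k,h_{k+1})$ is $q$-admissible for every $k\geq1$.
\end{thm}

\begin{thm}[Bj\"orner, Frankl and Stanley \cite{BFS}]\label{bfs}
The $h$-vectors of $(q-1)$-dimensional Cohen-Macaulay balanced complexes are exactly the $f$-vectors of $q$-colorable complexes.
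\end{thm}

All algebras are commutative and standard graded, and quotients are taken by proper homogeneous ideals. For an Artinian algebra $B$ we write $h_k(B)=\dim_KB_k$ and $h(B)=(h_0(B),h_1(B),\ldots)$. If $y\in B_1$ is nonzero, the exact sequence
\[0\longrightarrow (B/(0:y))(-1)\longrightarrow B\longrightarrow B/(y)\longrightarrow 0\]
gives
\begin{equation}\label{step}
h_k(B)=h_k(B/(y))+h_{k-1}(B/(0:y)).
\end{equation}

Let $\D$ be a flag complex on the vertex set $V$. We denote by $G=G_\D$ the graph of its minimal nonfaces, and by $N(v)$ the set of neighbors of $v$ \emph{in $G$}. For $W\subseteq V$, the induced subcomplex and subgraph are $\D_W$ and $G_W$. Let $\nu(G)$ be the largest number of edges in an induced matching of $G$. By \cite[Lemma 2.2]{Ka}, $\nu(G)$ is at most the Castelnuovo-Mumford regularity of $K[\D]$. The regularity of a Cohen-Macaulay (CM) algebra is the degree of its $h$-vector. Hence
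\begin{equation}\label{nu}
\nu(G_\D)\leq\deg h(\D)\qquad\hbox{if $\D$ is CM.}
\end{equation}

Cohen-Macaulayness does not pass to induced subcomplexes, so our inductions will run over the following larger class.

\begin{definition}
A \emph{$\D$-algebra} is a quotient of $K[\D]/(\Theta)$, where $\Theta$ is a set of linear forms such that $K[\D]/(\Theta)$ is Artinian.
\end{definition}

\begin{remark}\label{basic}
Let $B$ be a $\D$-algebra, and set $B|_W=B/(x_v:v\notin W)$ for $W\subseteq V$.
\begin{enumerate}
\item Every quotient of $B$ is a $\D$-algebra, and $B|_W$ is a $\D_W$-algebra.
\item If $G_\D$ has no edges, then $K[\D]/(\Theta)$ is an Artinian polynomial ring, so $B=K$.
\item If $x_v\neq0$ in $B$, then $B/(0:x_v)$ is a quotient of $B|_{V\setminus N(v)}$.
\item If $\D$ is CM and $\Theta$ is a linear system of parameters, then $h(K[\D]/(\Theta))=h(\D)$.
\end{enumerate}
\end{remark}

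\section{$h$-vectors of Flag Complexes of Bounded Width}

A \emph{cut} of a finite set $X$ is a partition of $X$ into two nonempty \emph{sides}. Two cuts \emph{cross} if each side of the first meets each side of the second. In particular, a cut does not cross itself.

\begin{definition}
A \emph{cut system} for the flag complex $\D$ consists of a finite set $X$, nonempty subsets $X_v\subseteq X$ for $v\in V$, and a set $\HH$ of cuts of $X$. A cut \emph{separates} $u$ and $v$ if $X_u$ and $X_v$ lie in opposite sides of it. We require that
\[\{u,v\}\notin\D\iff\hbox{some cut in $\HH$ separates $u$ and $v$}.\]
The \emph{width} of the system is the largest number of pairwise crossing cuts in $\HH$. The smallest width of a cut system for $\D$ is denoted by $\wid(\D)$.
\end{definition}

Sets with cuts are essentially the spaces with walls of Haglund and Paulin \cite{HP}. Related representations of graphs, by convex sets in median graphs, appear in \cite{Sv,CMS}.

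\begin{prop}\label{bounds}
Let $\D$ be a flag complex. Then $\wid(\D)\leq q$ in each of the following cases:
\begin{enumerate}
\item $\dim\D=q-1$.
\item The graph of $\D$ is an intersection of $q$ chordal graphs on $V$. This includes nerves of axis-parallel boxes in $\mathbb R^q$.
\item $\D$ is the nerve of a family of nonempty convex subcomplexes of a finite $q$-dimensional CAT(0) cube complex.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), let $X$ be the set of faces of $\D$, including $\emptyset$. Let $X_v$ be the set of faces containing $v$, and take the cuts $H_v=\{X_v,X\setminus X_v\}$. If $\{u,v\}\in\D$, then $X_u$ meets $X_v$ and no cut separates $u$ and $v$. Otherwise $H_u$ separates them and does not cross $H_v$. So this is a cut system, and pairwise crossing cuts correspond to a face.

For (2), write the $i$-th chordal graph as the intersection graph of subtrees $T_{i,v}$ of a tree $T_i$ (see \cite{Ga}). Let $X$ be the product of the vertex sets of the $T_i$, and $X_v$ the product of those of the $T_{i,v}$. Each edge of each $T_i$ defines a cut. Two subtrees are disjoint exactly when an edge separates them, and cuts coming from the same tree do not cross.

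For (3), use the vertex sets and the cuts given by the hyperplanes. It is standard that disjoint convex subcomplexes are separated by a hyperplane, and that pairwise crossing hyperplanes meet in a cube.
\end{proof}

Fix a cut system of width $q\geq1$. We call $S\subseteq V$ \emph{thin} if there is a cut $H\in\HH$ such that every cut of $\HH$ separating two vertices of $S$ crosses $H$. The cuts crossing $H$ then form a cut system for $\D_S$, so
\begin{equation}\label{thin}
\wid(\D_S)\leq q-1.
\end{equation}
Subsets of thin sets are thin. The next lemma replaces the sweeping of a family of boxes by a hyperplane.

\begin{lemma}\label{sweep}
Let $S$ be a thin set that is maximal under inclusion, and let $S\subsetneq W\subseteq V$. Then there is $w\in W\setminus S$ such that $W\setminus N(w)$ is thin.
\end{lemma}
\begin{proof}
Let $H$ be a cut showing that $S$ is thin, and pick $u\in W\setminus S$. By maximality, some cut $H_1$ that does not cross $H$ separates two vertices of $S\cup\{u\}$. It separates no two vertices of $S$, so it separates $u$ from some $s\in S$. Let $Z_1$ be its side containing $X_u$. No $X_{s'}$ with $s'\in S$ lies in $Z_1$, since otherwise $H_1$ would separate $s'$ and $s$.

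Consider the sides of cuts of $\HH$ that lie in $Z_1$ and contain $X_w$ for some $w\in W$. Choose a minimal one $Z$, with a corresponding vertex $w$, and let $H'=\{Z,X\setminus Z\}$. Then $w\notin S$. Set
\[T=\{v\in W: X_v\cap Z\neq\emptyset\}.\]
The cut $H'$ separates $w$ from every vertex of $W\setminus T$, so $W\setminus N(w)\subseteq T$.

It remains to see that $T$ is thin. Suppose that $\{Y,Y'\}\in\HH$ separates $v,v'\in T$, with $X_v\subseteq Y$ and $X_{v'}\subseteq Y'$. Then both $Y$ and $Y'$ meet $Z$. If $Y$ were contained in $Z$, it would be a proper subset of $Z$ containing $X_v$, against the choice of $Z$. The same holds for $Y'$. Hence $\{Y,Y'\}$ crosses $H'$.
\end{proof}

In the proof below, the choice of a largest piece and the coning over compressed complexes follow Frohmader's argument for cliques \cite{Fr}.

\begin{thm}\label{widththm}
Let $\D$ be a flag complex of width at most $q$. For every $\D$-algebra $B$, the vector $h(B)$ is the $f$-vector of a $q$-colorable complex. In particular this holds for $h(\D)$ if $\D$ is CM.
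\end{thm}
\begin{proof}
We use induction on $q$, and may assume that $\wid(\D)=q$. If $q=0$, then $G_\D$ has no edges and $B=K$. Let $q\geq1$, and fix a cut system of width $q$ and an integer $k\geq1$. By Theorem \ref{ffk} it suffices to show that $(h_k(B),h_{k+1}(B))$ is $q$-admissible.

Choose a thin set $S$ for which $h_k(B|_S)$ is largest. Enlarging $S$ cannot decrease this number, so we may take $S$ maximal under inclusion. Lemma \ref{sweep} gives a chain
\[V=W_0\supset W_1\supset\cdots\supset W_m=S,\qquad W_i=W_{i-1}\setminus\{w_i\},\]
in which every $S_i=W_{i-1}\setminus N(w_i)$ is thin. For each $i$ such that $x_{w_i}\neq0$ in $B|_{W_{i-1}}$, let $P_i=B|_{W_{i-1}}/(0:x_{w_i})$. Summing \eqref{step} over these $i$, we get
\begin{equation}\label{sum}
h_j(B)=h_j(B|_S)+\sum_ih_{j-1}(P_i)\qquad\hbox{for all $j$.}
\end{equation}
By Remark \ref{basic}, $P_i$ is a quotient of $B|_{S_i}$. The choice of $S$ therefore gives
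\begin{equation}\label{dominate}
h_k(P_i)\leq h_k(B|_S).
\end{equation}
By \eqref{thin} and induction, $h(B|_S)$ and all the $h(P_i)$ are $f$-vectors of compressed subcomplexes of $C_{q-1}$.

Let $\G_0$ be the compressed complex with $f$-vector $h(B|_S)$. Whenever $h_k(P_i)>0$, let $\G_i$ be the complex generated by the first $h_k(P_i)$ $k$-sets of $C_{q-1}$. It has at most $h_{k-1}(P_i)$ $(k-1)$-sets, and it lies in $\G_0$ by \eqref{dominate}. Attach to $\G_0$ a cone over each $\G_i$, with distinct new apexes, and give all the apexes one new color. The resulting complex is $q$-colorable. By \eqref{sum} it has at most $h_k(B)$ $k$-sets and exactly $h_{k+1}(B)$ $(k+1)$-sets.
\end{proof}

\begin{remark}
The bound is sharp: for $n\geq2q$, the complex $T(n,q)$ is CM, has width at most $q$, and has an $h$-vector of degree $q$. Taking $q=\dim\D+1$ and using Theorem \ref{bfs}, one recovers the statement of Conjecture \ref{kalai}.
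\end{remark}

\section{Cohen-Macaulay Flag Complexes of Arbitrary Dimension}

The width may exceed the degree of the $h$-vector (Example \ref{dunce}), so the main theorem needs a different argument. We will show that the Hilbert function of a $\D$-algebra grows more slowly than the Kruskal-Katona bound allows, by an amount that depends only on $\nu(G_\D)$ and on the degree.

For $k\geq1$, a real number $a\geq0$ and an Artinian algebra $B$, set
\[\varphi_k(a)=\frac{(k!\,a)^{1+1/k}}{(k+1)!},\qquad \delta_k(B)=h_{k+1}(B)-h_k(B).\]
The function $\varphi_k$ is increasing and convex, with $\varphi_k'(a)=(k!\,a)^{1/k}/k$. For $\eps\geq0$, we say that $B$ is \emph{$(k,\eps)$-sparse} if
\[\delta_k(B)\leq e^{-(k+1)\eps}\varphi_k(h_k(B)).\]
This condition gets weaker as $\eps$ decreases, and the algebra $K$ always satisfies it. We use $\delta_k$ in place of $h_{k+1}$ so that the next lemma also applies to linear forms whose square is not zero.

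\begin{lemma}\label{deletion}
Let $B$ be an Artinian algebra, $0\neq y\in B_1$, $B'=B/(y)$ and $P=B/(0:y)$. Let $k\geq1$, $\eps\geq0$ and $0<\lambda\leq1$. Assume that $h_k(P)\leq\lambda h_k(B)$ and, if $k\geq2$, that $P$ is $(k-1,\eps)$-sparse. Then
\[\delta_k(B)-\delta_k(B')\leq e^{-(k-1)\eps}\lambda^{1/k}\bigl(\varphi_k(h_k(B))-\varphi_k(h_k(B'))\bigr).\]
\end{lemma}
\begin{proof}
Put $p=h_{k-1}(P)$ and $m=h_k(P)-p$. By \eqref{step} we have $h_k(B)-h_k(B')=p$, and the left hand side equals $m$. So we may assume $m>0$. The first hypothesis gives
\[m\leq\lambda h_k(B)-p\leq\lambda h_k(B').\]
We also have
\[(k!\,m)^{1-1/k}\leq e^{-(k-1)\eps}(k-1)!\,p.\]
For $k\geq2$ this is the second hypothesis, and for $k=1$ both sides equal $1$. Multiplying by $(k!\,m)^{1/k}\leq(\lambda\,k!\,h_k(B'))^{1/k}$ and dividing by $k!$, we obtain
\[m\leq e^{-(k-1)\eps}\lambda^{1/k}\,p\,\varphi_k'(h_k(B')).\]
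The convexity of $\varphi_k$ finishes the proof.
\end{proof}

Since $P$ is a quotient of $B$, the value $\lambda=1$ is always allowed.

We now come to the central step. Take any minimal nonface $\{u,v\}$. If the variables that kill $x_u$ or $x_v$ generate a large ideal, we delete $x_u$ or $x_v$ at no loss. If they generate a small ideal, we delete all of them. This causes a small loss, but it lowers the induced matching number, and that gain is larger.

\begin{prop}\label{growth}
Let $\D$ be a flag complex with $\nu(G_\D)\leq\nu$, and let $k\geq1$. Then every $\D$-algebra $B$ is $(k,\eps)$-sparse for
\[\eps=\eps(\nu,k)=\frac1{14\nu+10k}.\]
\end{prop}
\begin{proof}
We argue by lexicographic induction on $(k,\nu,h_1(B))$, for all $\D$ at once. Assume $B\neq K$. After passing to an induced subcomplex, we may also assume that every variable is nonzero in $B$. By Remark \ref{basic} the graph $G=G_\D$ has an edge $\{u,v\}$, so $\nu\geq1$.

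If $k\geq2$, every quotient of $B$ is $(k-1,\eps)$-sparse by induction, because $\eps(\nu,k-1)\geq\eps$. Thus Lemma \ref{deletion} is available for $B$ and for all its quotients. Let $a=h_k(B)$ and consider the ideals
\[I=(x_w:w\in N(u)),\qquad J=(x_w:w\in N(v))\]
of $B$. By symmetry we may assume $h_k(B/I)\leq h_k(B/J)$.

\smallskip
\emph{Case 1: $h_k(B/I)\leq e^{-2k\eps}a$.} The algebra $B/(0:x_u)$ is a quotient of $B/I$. So Lemma \ref{deletion} applies with $y=x_u$ and $\lambda=e^{-2k\eps}$. For $B'=B/(x_u)$ it gives
\[\delta_k(B)-\delta_k(B')\leq e^{-(k+1)\eps}\bigl(\varphi_k(a)-\varphi_k(h_k(B'))\bigr).\]
As $B'$ is $(k,\eps)$-sparse by induction, so is $B$.

\smallskip
\emph{Case 2: $h_k(B/I)>e^{-2k\eps}a$.} Then $a>0$, and $I_k$ and $J_k$ both have dimension less than $(1-e^{-2k\eps})a\leq 2k\eps a$. For $C=B/(I+J)$ and $c=h_k(C)$ we deduce
\begin{equation}\label{large}
c\geq(1-4k\eps)a.
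\end{equation}
We have $C=B|_W$ with $W=V\setminus(N(u)\cup N(v))$. Adding $\{u,v\}$ to an induced matching of $G_W$ gives an induced matching of $G$, so $\nu(G_W)\leq\nu-1$. By induction, $C$ is $(k,\eps')$-sparse for $\eps'=\eps(\nu-1,k)$.

Now pass from $B$ to $C$ by factoring out one nonzero variable at a time, and apply Lemma \ref{deletion} with $\lambda=1$ at each step. Adding up, we get
\begin{equation}\label{mix}
\delta_k(B)\leq e^{-(k+1)\eps'}\varphi_k(c)+e^{-(k-1)\eps}\bigl(\varphi_k(a)-\varphi_k(c)\bigr).
\end{equation}
Set $t=\varphi_k(c)/\varphi_k(a)$. The right hand side of \eqref{mix} is at most $e^{-(k+1)\eps}\varphi_k(a)$ exactly when
\begin{equation}\label{goal}
t\bigl(1-e^{-(k+1)(\eps'-\eps)}\bigr)\geq(1-t)(e^{2\eps}-1).
\end{equation}

To check this, let $s=4(k+1)\eps$. From $1/\eps\geq10(k+1)+4$ we get
\[\eps\leq1/24,\qquad s\leq0.4-1.6\eps.\]
By \eqref{large} and Bernoulli's inequality, $t\geq(1-4k\eps)^{1+1/k}\geq1-s$. Moreover $\eps'-\eps=14\eps\eps'\geq14\eps^2$, so $(k+1)(\eps'-\eps)\geq z$, where $z=3.5s\eps\leq1.4\eps$. Since $1-e^{-z}\geq z(1-z/2)$, the left hand side of \eqref{goal} is at least
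\[(0.6+1.6\eps)\cdot3.5s\eps\,(1-0.7\eps)=(2.1+4.13\eps-3.92\eps^2)\,s\eps\geq(2+4\eps)\,s\eps.\]
Since $1-t\leq s$ and $e^{2\eps}-1\leq2\eps+4\eps^2$, the right hand side is at most $(2+4\eps)s\eps$. This proves \eqref{goal}.
\end{proof}

It remains to turn sparseness into the exact inequalities of Theorem \ref{ffk}.

\begin{lemma}\label{convert}
Let $B$ be an Artinian algebra such that $h(B)$ is the $f$-vector of a simplicial complex. Let $k\geq1$ and $q\geq60(k+1)$ be integers. If $B$ is $(k,\frac{25}{6q})$-sparse, then $(h_k(B),h_{k+1}(B))$ is $q$-admissible.
\end{lemma}
\begin{proof}
Write $a=h_k(B)$ and $b=h_{k+1}(B)$. Suppose first that $a<\binom qk$. By the Kruskal-Katona theorem, the first $b$ $(k+1)$-subsets of the positive integers in the rev-lex order generate a complex with at most $a$ $k$-sets. They cannot include all the $(k+1)$-subsets of $[q]$, so they all lie in $[q]$. That complex is thus $q$-colorable.

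If $a\geq\binom qk=t_k(q,q)$, choose $n\geq q$ with
\[t_k(n,q)\leq a<t_k(n+1,q).\]
It is enough to prove that $b\leq t_{k+1}(n,q)$. Some vertex of $T(n+1,q)$ lies in at most a fraction $k/(n+1)$ of the $k$-sets. Deleting it shows that $t_k(n,q)\geq(1-k/q)a$. Each $k$-set of $T(n,q)$ lies in at least $n-k\lceil n/q\rceil\geq n(1-2k/q)$ of its $(k+1)$-sets. Hence
\begin{equation}\label{lower}
(k+1)\,t_{k+1}(n,q)\geq an\left(1-\frac{3k}q\right).
\end{equation}

On the other hand $k!\,a\leq(n+1)^k$, so $(k+1)\varphi_k(a)=a(k!\,a)^{1/k}\leq a(n+1)$. The number $z=25(k+1)/(6q)$ is at most $2/25$, and therefore
\[e^{-z}\leq1-z(1-z/2)\leq1-\frac{4(k+1)}q.\]
Sparseness and $n\geq q$ now give
\[(k+1)b\leq(k+1)a+e^{-z}a(n+1)\leq an\left(\frac{k+2}q+e^{-z}\right)\leq an\left(1-\frac{3k+2}q\right).\]
We conclude by comparing with \eqref{lower}.
\end{proof}

\begin{thm}\label{main}
Let $\D$ be a flag complex that is Cohen-Macaulay over some field, and let $r=\deg h(\D)$. Then $h(\D)$ is the $f$-vector of a $100r$-colorable simplicial complex. Equivalently, it is the $h$-vector of a Cohen-Macaulay balanced complex of dimension less than $100r$.
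\end{thm}
\begin{proof}
We may assume $r\geq1$. Let $B$ be the quotient of $K[\D]$ by a linear system of parameters, and set $q=100r$. The vector $h(B)=h(\D)$ is the $f$-vector of a simplicial complex, by \cite{CCV} or by Theorem \ref{widththm}.

For $1\leq k\leq r-1$ we have $q\geq60(k+1)$ and
\[\eps(r,k)\geq\frac1{24r}=\frac{25}{6q}.\]
By \eqref{nu} and Proposition \ref{growth}, the algebra $B$ is $(k,\frac{25}{6q})$-sparse. So $(h_k(B),h_{k+1}(B))$ is $q$-admissible by Lemma \ref{convert}. For $k\geq r$ the pair is admissible because $h_{k+1}(B)=0$. The two assertions follow from Theorems \ref{ffk} and \ref{bfs}.
\end{proof}

\section{$h$-vectors of Quadratic Artinian Algebras}

An algebra is \emph{quadratic} if its defining ideal is generated in degree two. Such an ideal need not contain a product of two linear forms, so the proof of Proposition \ref{growth} does not carry over. Lemma \ref{deletion} alone still gives a polynomial bound.

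\begin{thm}\label{quadratic}
Let $A$ be a quadratic Artinian $K$-algebra whose $h$-vector has degree $r$. If $h(A)$ is the $f$-vector of a simplicial complex, then it is the $f$-vector of a $10r^4$-colorable simplicial complex.
\end{thm}
\begin{proof}
The cases $r\leq1$ are trivial, so let $r\geq2$. Set
\[\eps_k=\frac2{k(k+1)\,r(r+1)}.\]

\emph{Claim. Every quotient $B$ of $A$ is $(k,\eps_k)$-sparse for all $k\geq1$.}

Let $k=1$ and $m=h_1(B)\geq1$. Dividing $A$ by the linear forms that vanish in $B$, we get a quadratic algebra in $m$ variables that surjects onto $B$ and is zero in degree $r+1$. If it has $g$ linearly independent quadratic relations, then
\[g\binom{m+r-2}{r-1}\geq\binom{m+r}{r+1},\qquad\hbox{so}\qquad g\geq\frac{m^2}{r(r+1)}=\eps_1m^2.\]
Consequently
\[\delta_1(B)\leq\binom{m+1}2-g-m\leq\frac{m^2}2(1-2\eps_1)\leq e^{-2\eps_1}\varphi_1(m).\]
For $k\geq2$, pass from $B$ to $K$ by factoring out one nonzero linear form at a time. By induction on $k$, Lemma \ref{deletion} applies at each step with $\lambda=1$ and $\eps=\eps_{k-1}$. Summing gives $\delta_k(B)\leq e^{-(k-1)\eps_{k-1}}\varphi_k(h_k(B))$. The claim follows, since $(k-1)\eps_{k-1}=(k+1)\eps_k$.

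Let $q=10r^4$ and $1\leq k\leq r-1$. Then $q\geq60(k+1)$ and $\eps_k\geq2/r^4\geq25/(6q)$. Lemma \ref{convert} and Theorem \ref{ffk} complete the proof.
\end{proof}

The defining ideal of a quadratic Artinian algebra in $n$ variables contains a regular sequence of $n$ quadrics. By \cite{OA}, in characteristic zero such an ideal has the Hilbert function of a monomial ideal containing $x_1^2,\ldots,x_n^2$. So in that case the hypothesis on $h(A)$ in Theorem \ref{quadratic} always holds. This is our only use of \cite{OA}.

\begin{example}
For quadratic algebras, $r$ colors are not enough. In characteristic zero, five general quadrics in four variables define an algebra with $h$-vector $(1,4,5)$, while a bipartite graph on four vertices has at most four edges.
\end{example}

\section{Further Results and Examples}

Theorem \ref{widththm} does not assume that $\D$ is CM, and it bounds the face numbers of every flag complex. For nerves of boxes in $\mathbb R^q$ the next statement is Eckhoff's upper bound theorem \cite{Ec}. For $q=d$ it is the theorem of Tur\'an and Zykov.

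\begin{corollary}\label{eckhoff}
Let $\D$ be a $(d-1)$-dimensional flag complex on $n$ vertices with $\wid(\D)\leq q$, where $1\leq q\leq d$. Then, for $1\leq i\leq d$,
\[f_{i-1}(\D)\leq\sum_{k=0}^i t_k(n-d,q)\binom{d-k}{i-k}.\]
Equality holds for the join of $T(n-d+q,q)$ with a simplex on $d-q$ vertices.
\end{corollary}
\begin{proof}
Take generic linear forms $\theta_1,\ldots,\theta_d$, and let $R=K[\D]/(\theta_1,\ldots,\theta_{i-1})$. For an $i$-set $F$ of $\D$, the ring $R/(x_v:v\notin F)$ is a polynomial ring in one variable. The monomial $\prod_{v\in F}x_v$ is nonzero there, and the monomials of the other $i$-sets vanish. Hence $f_{i-1}(\D)\leq\dim_KR_i$.

As a module over $K[\theta_i,\ldots,\theta_d]$, the ring $R$ is generated by lifts of a homogeneous basis of $B=K[\D]/(\theta_1,\ldots,\theta_d)$. Therefore
\[\dim_KR_i\leq\sum_{k=0}^i h_k(B)\binom{d-k}{i-k}.\]
Since $h_1(B)=n-d$, Theorem \ref{widththm} gives $h_k(B)\leq t_k(n-d,q)$. Finally, the join in the statement has width at most $q$ by Proposition \ref{bounds}(2), and its $h$-numbers are $t_k(n-d,q)$.
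\end{proof}

\begin{remark}
Frohmader's theorem also follows from Theorem \ref{widththm}. Given a $(q-1)$-dimensional flag complex $\G$, attach a new leaf $v'$ to each vertex $v$ of $G_\G$. By \cite[Proposition 4.1]{CV}, the associated flag complex $\D$ is CM with $h(\D)=f(\G)$. Take the cut system for $\G$ from the proof of Proposition \ref{bounds}(1), and put $X_{v'}=X\setminus X_v$. This is a cut system for $\D$ with the same cuts, so $\wid(\D)\leq q$.
\end{remark}

When the width of a CM flag complex equals the degree $r$ of its $h$-vector, Theorem \ref{widththm} shows that $r$ colors suffice. The two numbers can differ.

\begin{example}\label{dunce}
Let $\D$ be the barycentric subdivision of a triangulated dunce hat. It is flag, CM, two-dimensional and acyclic, so $h_3(\D)=0$. Every vertex link contains a cycle. Hence, for $B$ the quotient of $K[\D]$ by a linear system of parameters, $h_2(B|_{V\setminus N(w)})>0$ for all $w\in V$. In particular $\deg h(\D)=2$.

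If $\D$ had a cut system of width $2$, some $V\setminus N(w)$ would be thin. This is clear if $V$ is thin, and otherwise it follows from Lemma \ref{sweep}. Then \eqref{thin} and Theorem \ref{widththm} would force $h_2(B|_{V\setminus N(w)})=0$. So $\wid(\D)=3$.
\end{example}

We have not tried to optimize the constant in Theorem \ref{main}. For the pair $(h_1,h_2)$, a direct count of edges gives the constant $2$ in general and the optimal constant $1$ for shellable complexes.

\begin{prop}\label{turan}
Let $\D$ be a CM flag complex with $h$-vector $(1,h_1,\ldots,h_r)$, where $r\geq1$. Then $h_2\leq t_2(h_1,2r)$. If $\D$ is shellable, for instance vertex decomposable, then $h_2\leq t_2(h_1,r)$.
\end{prop}
\begin{proof}
Let $p=r$ if $\D$ is shellable, and $p=2r$ otherwise.

\emph{Claim. Every $W\subseteq V$ has a subset $R$ with $|R|\leq p$ such that $W\setminus\bigcup_{v\in R}N(v)$ is a face.}

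In general, take the vertices of a maximal induced matching of $G_W$ and use \eqref{nu}. If $\D$ is shellable, let $F_1,F_2,\ldots$ be a shelling with restriction faces $R_1=\emptyset,R_2,\ldots$, all of which have at most $r$ elements. Take the largest $j$ with $R_j\subseteq W$. If $w\in W$ has no neighbor in $R_j$ in the graph $G$, then $R_j\cup\{w\}$ is a face. So $R_i\subseteq R_j\cup\{w\}\subseteq F_i$ for some $i$. The first inclusion forces $i\leq j$, and the second forces $i\geq j$. Thus $w\in F_j$, and $R=R_j$ proves the claim.

By the claim, an induced subgraph of $G$ whose smallest vertex cover has $\tau\geq1$ elements has a vertex of degree at least $\lceil\tau/p\rceil$. Deleting that vertex lowers $\tau$ by at most one. For $G$ itself $\tau=h_1$, so $|E(G)|\geq\sum_{i=1}^{h_1}\lceil i/p\rceil$. It follows that
\[h_2=\binom{h_1+1}2-|E(G)|\leq\sum_{i=1}^{h_1}\bigl(i-\lceil i/p\rceil\bigr)=t_2(h_1,p).\qedhere\]
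\end{proof}

\end{document}
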